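\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
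\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\fin}{\mathrm{fin}}

\begin{document}
\title{Justification of the Lagrangian two-scale reduction\\
for strongly nonlinear oscillations in the atomic chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two-scale reduction of Giannoulis, Herrmann and Mielke derives macroscopic
Lagrangian and Hamiltonian structures from a lattice. It is formal, and its
oscillatory microstructures are harmonic. We remove both restrictions on the
hyperbolic scale, where the reduced model is Whitham's modulation system.

In the first part we prove that the atomic chain follows this system with a uniform
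error of order $\eps$, for as long as the macroscopic solution is smooth. The
amplitude may be large, and no integrability, gauge symmetry or analyticity is
used. The main assumptions are well-prepared data, strict hyperbolicity, and
spectral stability of the underlying periodic waves with non-degenerate eigenvalue
collisions. We also prove that spectral stability is necessary.

In the second part we verify the assumptions for Klein--Gordon and
Fermi--Pasta--Ulam chains. We also give a convex chain for which the approximation
breaks down immediately, although the modulation system is strictly hyperbolic and
its solution is smooth.
\end{abstract}

\section{Introduction}

If the atoms of a lattice oscillate with an amplitude of order one, a macroscopic
model has to describe the transport of these oscillations together with the mean
motion. We study this problem for the atomic chain
\begin{equation}\label{chain}
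\ddot x_j=\Phi_1'(x_{j+1}-x_j)-\Phi_1'(x_j-x_{j-1})-\Phi_0'(x_j),\qquad j\in\Z,
\end{equation}
on the hyperbolic scale $\tau=\eps t$, $y=\eps j$.

Giannoulis, Herrmann and Mielke \cite{GHM08} obtain macroscopic models for
\eqref{chain} by adding a phase variable, applying an exact two-scale
transformation, and restricting the expanded Lagrangian to the critical set of its
leading order term. Their theorems identify the reduced Lagrangian and Hamiltonian,
but make no statement about solutions of the chain. Moreover, the critical set is
assumed to be a linear space, which confines the oscillatory examples to small
amplitudes. For amplitudes of order one the critical set is a manifold of periodic
travelling waves, and one arrives at Whitham's modulation theory \cite{Whi74}. This
case is left open in \cite[\S3.6]{GHM08}. Here we carry out the reduction in this
case and determine when the chain obeys the reduced model.

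\subsection{The justification problem}

The small-amplitude models in \cite{GHM08} have been justified by separate
arguments, see for instance \cite{GM06,KL26}. Much less is known for large
amplitudes. Modulation equations for lattices were derived in
\cite{HLM94,FV99,DHM06}. Dreyer, Herrmann and Mielke \cite{DHM06} conjectured their
validity for the nonlinear chain, and proved it for the harmonic chain and for hard
spheres. Numerical evidence is given in \cite{DH08}, and the Toda chain can be
treated by integrable methods \cite{DM98}. For general lattices, Kabil and Rodrigues
\cite{KR16} showed that the modulation system describes the long-wave spectrum of a
periodic wave.

For Hamiltonian PDEs, nonlinear error estimates are available for plane waves of
nonlinear Schr\"odinger equations, with analytic data \cite{DS09,BKS20} and, in the
defocusing case, with Sobolev data \cite{BKZ21}. There a gauge symmetry turns the
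wave into a constant state. Recently, Bukieda and de Rijk \cite{BdR26} proved the
nonlinear stability of a single cnoidal KdV wave under localized perturbations,
using a conserved energy with semi-definite Hessian. We know of no earlier error
estimate for modulated large-amplitude waves of \eqref{chain} with smooth,
non-integrable potentials.

\subsection{General approach to the justification}

Let $p(\tau,y)$ be a smooth solution of the strictly hyperbolic modulation system on
an arbitrary interval $[0,\tau_\fin]$. In \S\ref{s:red} we construct approximate
solutions $z^N$ of the chain to every order $N$. Our main result,
Theorem~\ref{t:main}, is the estimate
\[
\sup_{0\le\eps t\le\tau_\fin}\|z(t)-z^N(t)\|_{\ell^\infty}\le
C\eps^{-1}(\eta+\eps^N)\qquad\text{if}\quad
\eta=\|z(0)-z^N(0)\|_{\ell^\infty}\le c\,\eps^{3/2}
\]
for exact solutions $z$. It holds if the waves are spectrally stable and their
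eigenvalues collide only in a non-degenerate way. The factor $\eps^{-1}$ is optimal.
Conversely, by Theorem~\ref{t:fail} the estimate is false whenever one of the waves
is spectrally unstable.

The energy of the chain does not control perturbations of a travelling wave, so the
central step is to construct a substitute. We replace the phase by its discrete
gradient, which removes the Jordan block caused by phase shifts. We then symmetrize
finitely many groups of Bloch eigenvalues and sum over an aliasing symmetry of the
lattice. The result is a positive quadratic form with rapidly decaying coefficients,
which is conserved up to relative errors $O(\eps)$ per unit time when the wave is
modulated.

Several ingredients are borrowed. Measuring the phase through its gradient is
familiar from \cite{DSSS09,Rod18,BdR26}, and higher order correctors are combined
with an energy estimate in \cite{BKZ21}. The sign condition is Krein's, see
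\cite{YS75}. Our positivity proof adapts the passage from resolvent estimates to
observability in \cite{BZ04}.

\subsection{Results for KG and FPU chains}

In \S\ref{s:ex} we apply the theory to the two chains of \cite{GHM08}. For weakly
coupled Klein--Gordon (KG) chains and waves of any amplitude, one explicit sign
decides between validity and failure. For nearly harmonic Fermi--Pasta--Ulam (FPU)
chains, strict hyperbolicity implies validity if the wave number lies in
$(\pi/2,3\pi/2)$.

It is natural to hope that strict hyperbolicity is always sufficient. This is false:
we find a uniformly convex FPU chain and a smooth solution of its strictly
hyperbolic modulation system from which the chain departs at macroscopic times
tending to zero. The cause is a short-wave instability. Such instabilities are known
from other models \cite{MB98,DT17}, and were recently computed for a continuum
version of the FPU chain \cite{HV26}.

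\section{Two-scale reduction with nonlinear microstructure}\label{s:red}

The potentials are smooth and have bounded second derivatives. The latter condition
only serves to make all solutions global. We treat two cases together.
\begin{itemize}
\item \emph{FPU case}, $\Phi_0\equiv0$. We set $z_j=(x_{j+1}-x_j,\dot x_j)$ and $d=4$.
\item \emph{Pinned case}, $\Phi_0\not\equiv0$. We set $z_j=(x_j,\dot x_j)$ and $d=2$.
The quantities $Y$, $r$, $v$ below are then zero, and the equations belonging to them
are omitted.
\end{itemize}
In both cases \eqref{chain} reads $\dot z_j=F(z_{j-1},z_j,z_{j+1})$ with $F$ smooth
and globally Lipschitz. We write $T^1=\R/2\pi\Z$, and $\av{\cdot}$ is the mean over
the phase $\phi\in T^1$. The space $C_b^\infty$ consists of the functions that are
bounded together with all their derivatives.

\subsection{The transformed chain}

We use the two-scale ansatz
\[
x_j(t)=\eps^{-1}Y(\tau,y)+U\big(\tau,y,\eps^{-1}\Theta(\tau,y)\big).
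\]
On functions of $(\tau,y,\phi)$, the time derivative and the lattice shifts become
\[
D=\Theta_\tau\partial_\phi+\eps\partial_\tau,\qquad
(\cT^{\pm1}f)(y,\phi)=f\Big(y\pm\eps,\ \phi+\frac{\Theta(y\pm\eps)-\Theta(y)}{\eps}\Big).
\]
They commute with each other and with $\partial_\phi$. The velocity is $V=Y_\tau+DU$,
and the distance is $R=(\cT-1)(\eps^{-1}Y+U)$. The transformed Lagrangian has the
density $\av{\frac12V^2-\Phi_1(R)-\Phi_0(U)}$, and the residual of \eqref{chain} is
\[
\cE=DV-(1-\cT^{-1})\Phi_1'(R)+\Phi_0'(U).
\]
Since $DU_\phi=V_\phi$ and $(\cT-1)U_\phi=R_\phi$, we have the exact identity
\begin{equation}\label{noether}
\begin{pmatrix}\av{\cE U_\phi}\\ \av{\cE}\end{pmatrix}=\eps\,\cC,\qquad
\cC=\partial_\tau\begin{pmatrix}\av{VU_\phi}\\ \av V\end{pmatrix}
-\frac{1-\cT^{-1}}{\eps}
\begin{pmatrix}\av{\Phi_1'(R)\,\cT U_\phi}\\ \av{\Phi_1'(R)}\end{pmatrix},
\end{equation}
whose second row is present only in the FPU case. Both $\cE$ and $\cC$ are smooth in
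$\eps$ up to $\eps=0$.

\subsection{Leading order reduction}

Put $(\om,k,v,r)=(\Theta_\tau,\Theta_y,Y_\tau,Y_y)$ and $Sf=f(\cdot+k)$. A prime on a
profile denotes $\partial_\phi$. At $\eps=0$ the Lagrangian density is
\[
L_0=\av{\tfrac12(v+\om U')^2-\Phi_1(r+SU-U)-\Phi_0(U)}.
\]
We parametrize its critical points by the wave action $I$, that is, we solve
\begin{equation}\label{tw}
\om^2U''-(1-S^{-1})\Phi_1'(r+SU-U)+\Phi_0'(U)=0,\qquad \om\av{U'^2}=I
\end{equation}
for $(U,\om)$. Each solution gives a travelling wave $x_j=rj+vt+U(\om t+kj)$. The
parameters are $p=(k,I,r,v)$ in the FPU case and $p=(k,I)$ in the pinned case.

Let $\cP\subset\R^d$ be open, and let $(\sU(p,\cdot),\om(p))$ be a smooth family of
solutions to \eqref{tw} with $\om\ne0$. In the FPU case we take $\sU$ independent of
$v$ and of mean zero. Let $\sR=r+S\sU-\sU$, and let $\sZ(p,\phi)\in\R^2$ be the
profile of $z_j$. Let $\cN$ be the span of $\sU'$ in the pinned case, and of $\sU'$
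and $1$ in the FPU case. The linearization of \eqref{tw} in $(U,\om)$ is
\begin{equation}\label{bordered}
(u,\hat\om)\mapsto\big(\cL u+2\om\hat\om\,\sU'',\ -2\om\av{\sU'u'}-\hat\om\av{\sU'^2}\big),
\end{equation}
where $\cL=\om^2\partial_\phi^2+(S-1)^*\Phi_1''(\sR)(S-1)+\Phi_0''(\sU)$. This operator
is self-adjoint and has compact resolvent.

\begin{definition}
The family is \emph{regular} if for all $p\in\cP$
\begin{itemize}
\item[(R1)] the kernel of \eqref{bordered} is $\cN\times\{0\}$, and
\item[(R2)] $\sZ'(p,\phi)\neq0$ for all $\phi$.
\end{itemize}
\end{definition}
All families in this paper are regular.

\begin{remark}\label{r:smooth}
The shift $S$ is not smooth in $k$ on a fixed Sobolev space, but each $k$-derivative
costs only one $\phi$-derivative. All operators that we invert are ordinary
differential operators with constant leading coefficient, plus lower order terms.
They therefore depend continuously on the parameters and are invertible on the whole
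Sobolev scale. Taking difference quotients shows that their inverses, their Riesz
projections, and solutions given by the implicit function theorem are smooth in the
parameters when regarded in $C^\infty(T^1)$. We use this without further mention.
\end{remark}

The reduced Lagrangian is $L_0$ restricted to the family. In agreement with the
Principle of Consistent Expansions of \cite{GHM08}, its Legendre transform is the
restricted energy
\[
H(p)=v^2+\om I-L_0=\av{\tfrac12(v+\om\sU')^2+\Phi_1(\sR)+\Phi_0(\sU)}.
\]
Since $(\sU,\om)$ is a critical point of $L_0-\om I$, we find
\[
H_I=\om,\qquad H_k=\av{\Phi_1'(\sR)S\sU'},\qquad H_v=v,\qquad H_r=\av{\Phi_1'(\sR)}.
\]
Hence, for $U=\sU(p,\cdot)$, the equation $\cC|_{\eps=0}=0$ and the compatibility
conditions for $\Theta$ and $Y$ form Whitham's system
\begin{equation}\label{whitham}
k_\tau=(H_I)_y,\qquad I_\tau=(H_k)_y,\qquad r_\tau=(H_v)_y,\qquad v_\tau=(H_r)_y,
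\end{equation}
which we abbreviate as $p_\tau=\sW(p)p_y$. It is \emph{strictly hyperbolic} at $p$ if
$\sW(p)$ has $d$ distinct real eigenvalues. A \emph{smooth modulation} is a solution
$p\in C_b^\infty([0,\tau_\fin]\times\R)$ with values in a compact set $K\subset\cP$,
together with potentials satisfying $\dd\Theta_0=\om\,\dd\tau+k\,\dd y$ and
$\dd Y_0=v\,\dd\tau+r\,\dd y$. We put $U_0=\sU(p,\phi)$.

\subsection{Higher order corrections}

\begin{lemma}\label{l:wkb}
Consider a smooth modulation, and let \eqref{whitham} be strictly hyperbolic on $K$.
There are $U_n,\Theta_n,Y_n\in C_b^\infty$, $n\ge1$, with $\Theta_n=Y_n=0$ at $\tau=0$,
such that for each $N\geq0$ the sum $(U,\Theta,Y)=\sum_{n=0}^N\eps^n(U_n,\Theta_n,Y_n)$
satisfies $\cE=O(\eps^{N+1})$ and $\cC=O(\eps^{N+1})$ in $C_b^\infty$.
\end{lemma}

\begin{proof}
For $N=0$ this is \eqref{tw} and \eqref{whitham}. Suppose that the sum up to $N-1$
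gives $\cE=\eps^Ne+O(\eps^{N+1})$ and $\cC=O(\eps^N)$. Then $e\perp\cN$ by
\eqref{noether}. By (R1) there is a unique pair $(u^*,\om^*)$ with $u^*\perp\cN$ which
\eqref{bordered} maps to $(-e,0)$. With an unknown function
$\hat p=(\hat k,\hat I,\hat r,\hat v)$ of $(\tau,y)$ we set
\[
U_N=u^*+\partial_p\sU\,\hat p,\qquad
\dd\Theta_N=(\om^*+\partial_p\om\,\hat p)\,\dd\tau+\hat k\,\dd y,\qquad
\dd Y_N=\hat v\,\dd\tau+\hat r\,\dd y.
\]
This cancels $e$ for every $\hat p$, because the terms with $\hat p$ are tangent to
the family of waves. It remains to make the two one-forms closed and to cancel the
coefficient of $\eps^N$ in $\cC$. These conditions read
$\hat p_\tau=(\sW(p)\hat p)_y+f$, where $f\in C_b^\infty$ is already known. This linear
strictly hyperbolic system has a solution $\hat p\in C_b^\infty$ on $[0,\tau_\fin]$ with
$\hat p(0,\cdot)=0$. We obtain $\Theta_N$ and $Y_N$ by integrating in $\tau$.
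\end{proof}

For the sum of order $N$, let $Z=(R,V)$ in the FPU case and $Z=(U,V)$ in the pinned
case. Then $Z=\sZ(p,\phi)+O(\eps)$ and
\begin{equation}\label{resid}
DZ=F(\cT^{-1}Z,Z,\cT Z)+O(\eps^{N+1}).
\end{equation}
We define the approximate solution by
$z^N_j(t)=Z(\eps t,\eps j,\eps^{-1}\Theta(\eps t,\eps j))$.

\begin{remark}\label{r:parity}
The phase shift $\Theta_1$ vanishes if $\Phi_1$ and $\sU$ are even, and in the FPU case
if $\sU$ is odd. Indeed, replace $(\eps,U(\phi))$ by $(-\eps,U(-\phi))$ or by
$(-\eps,-U(-\phi))$, respectively. This reflects $\cE$ in the same way as $U$ and
leaves $\cC$ unchanged. For $N=1$, therefore, $e$ and $u^*$ have the parity opposite
to that of $\sU$, and $\om^*=0$. Then $\cC$ is even in $\eps$ for $U=U_0+\eps u^*$, so
$f=0$ and $\hat p=0$.
\end{remark}

\section{Justification of the reduced model}\label{s:just}

\subsection{Spectral stability}

Let $S_\xi=\e^{\iu\xi}S$ for $\xi\in T^1$. Perturbations
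$\e^{\la t+\iu\xi j}u(\om t+kj)$ of a travelling wave lead to the eigenvalue problem for
\[
\cA(p,\xi)=\begin{pmatrix}-\om\partial_\phi&1\\-\cV_\xi&-\om\partial_\phi\end{pmatrix},
\qquad \cV_\xi=(S_\xi-1)^*\Phi_1''(\sR)(S_\xi-1)+\Phi_0''(\sU),
\]
on $L^2(T^1;\C^2)$. This operator is a bounded perturbation of $-\om\partial_\phi$. It
has compact resolvent and smooth generalized eigenfunctions, and $\la$ is an
eigenvalue if and only if $\cL(\xi,\la)=(\la+\om\partial_\phi)^2+\cV_\xi$ has a kernel.

We use three symmetries. First, multiplication $E$ by $\e^{\iu\phi}$ gives the
\emph{aliasing symmetry}
\begin{equation}\label{alias}
E^{-m}\cA(p,\xi)E^m=\cA(p,\xi+mk)-\iu m\om,\qquad m\in\Z.
\end{equation}
It reduces spectral questions to the strip $|\im\la|\le|\om|/2$. Second, complex
conjugation maps $(\xi,\la)$ to $(-\xi,\bar\la)$. Third, $\cA$ is skew with respect to
the non-degenerate form
$\sigma(u,\tilde u)=\av{u_1\overline{\tilde u_2}-u_2\overline{\tilde u_1}}$. Hence its
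spectrum is symmetric under $\la\mapsto-\bar\la$, and the Hermitian \emph{Krein form}
$\iu\sigma$ is non-degenerate on the generalized eigenspace of each imaginary
eigenvalue. We call the points $(\xi,\la)=(mk,\iu m\om)$, $m\in\Z$, \emph{trivial}. They
are the aliases of $(0,0)$.

\begin{definition}
A wave is \emph{spectrally stable} if all eigenvalues of $\cA(p,\xi)$ are imaginary for
all $\xi$. Such a wave has \emph{non-degenerate spectrum} if each non-trivial eigenvalue
satisfies one of the following conditions.
\begin{itemize}
\item[(D1)] The Krein form is definite on its generalized eigenspace.
\item[(D2)] It is double and semisimple, and the two eigenvalue branches through it have
different slopes with respect to $\xi$.
\end{itemize}
\end{definition}
Simple eigenvalues satisfy (D1), so this is only a condition on collisions.

The second part of the next lemma is a version of the link between Whitham's system
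and the long-wave spectrum, compare \cite{KR16}.

\begin{lemma}\label{l:long}
(i) The eigenvalue $0$ of $\cA(p,0)$ has algebraic multiplicity $d$.
(ii) For each eigenvalue $c_0$ of $\sW(p)$, the operator $\cA(p,\xi)$ has an eigenvalue
$\iu\xi(c_0+o(1))$ as $\xi\to0$.
\end{lemma}

\begin{proof}
(i) For $X=(\sU,\om\sU')$ we have $\cA X'=0$, $\cA\,\partial_IX=\om_IX'$ and
$\sigma(X',\partial_IX)=\partial_I(\om\av{\sU'^2})=1$. In the FPU case also
$\cA(1,0)=0$ and $\cA(0,1)=(1,0)$. These $d$ vectors span an invariant subspace on which
$\cA$ is nilpotent and $\sigma$ is non-degenerate. Its $\sigma$-complement is invariant
as well. A kernel element in this complement has the form $(u,\om u')$ with $\cL u=0$
and $\av{\sU'u'}=0$. By (R1) it lies in the first subspace, so it vanishes.

(ii) Take $\eps=\xi$ and linearize $\cE$ and $\cC$ at the uniform wave in the direction
$(u,\vartheta,\upsilon)\e^{\iu(y+c\tau)}$ of $(U,\Theta,Y)$, where $u\perp\cN$ and
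$\vartheta,\upsilon\in\C$. After division by the exponential we obtain expressions
$\hat\cE$, $\hat\cC$, which are polynomial in $c$ and continuous in $\xi$ up to $\xi=0$.
They satisfy
\[
\hat\cE=\cL(\xi,\iu\xi c)\big(u+\xi^{-1}(\vartheta\sU'+\upsilon)\big),\qquad
\big(\av{\hat\cE\sU'},\av{\hat\cE}\big)=\xi\,\hat\cC .
\]
Let $\cF(\xi,c)$ map $(u,\vartheta,\upsilon)$ to the pair consisting of the
$\cN^\perp$-component of $\hat\cE$ and of $\hat\cC$. It is a Fredholm operator of index
zero from $(H^2\cap\cN^\perp)\times\C^{d/2}$ to $\cN^\perp\times\C^{d/2}$, and $\hat\cE=0$
on its kernel. For $\xi\neq0$, a kernel therefore yields the eigenvalue $\iu\xi c$.

For $\xi=0$, the equation $\hat\cE=0$ is the linearization of the first equation in
\eqref{tw} with $(\hat\om,\hat k,\hat v,\hat r)=\iu(c\vartheta,\vartheta,c\upsilon,\upsilon)$.
Let $\hat I$ be the resulting variation of $\om\av{U'^2}$. By (R1) we have
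$u=\partial_p\sU\,\hat p$ modulo $\cN$ and $\hat\om=\partial_p\om\,\hat p$. The remaining
equations then say $\sW\hat p=c\hat p$. The argument can be reversed, so $\cF(0,c)$ has
a kernel exactly when $c$ is an eigenvalue of $\sW$.

Thus $\cF(\xi,\cdot)^{-1}$ is bounded on any small circle around $c_0$, uniformly for
small $\xi$. If it existed on the whole disc along a sequence $\xi\to0$, the maximum
principle would bound it at $c_0$, and $\cF(0,c_0)$ would be injective. This
contradiction proves (ii).
\end{proof}

\subsection{Elimination of the phase}

Let $\mathsf n$ be the vector $\sZ'$ rotated by a right angle. By (R2) we can write a
perturbation of $z_j$ as $\psi_j\sZ'+\chi_j\mathsf n$, with the profiles evaluated at
$\om t+kj$. The linearized chain has the solution $\psi\equiv1$, $\chi\equiv0$. Hence
$(\dot\psi_j,\dot\chi_j)$ is a linear function of $\zeta_{j-1},\zeta_j,\zeta_{j+1}$, where
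\[
\zeta_j=(\psi_{j+1}-\psi_j,\ \chi_j).
\]
Taking differences, we get a closed system with smooth coefficients,
\begin{equation}\label{frozen}
\dot\zeta_j=\sum_{|n|\le2}B_n(p,\om t+kj)\,\zeta_{j+n}.
\end{equation}
Its Bloch operator $\cB(p,\xi)=-\om\partial_\phi+\sum_nB_nS_\xi^n$ also satisfies
\eqref{alias}. The passage from $(x,\dot x)$ to $\zeta$ defines an operator
$\iota(p,\xi)$ on profiles, and $\iota\cA=\cB\iota$.

\begin{lemma}\label{l:B}
(i) At each non-trivial point $(\xi,\la)$, the map $\iota$ is an isomorphism between the
generalized eigenspaces of $\cA$ and $\cB$.

(ii) For small $\xi$, the spectral subspace of $\cB(p,\xi)$ belonging to the eigenvalues
near $0$ has dimension $d$. In a local smooth basis, $\cB$ acts on it as
$\iu\xi M(p,\xi)$ with a smooth matrix $M$. If \eqref{whitham} is strictly hyperbolic at
$p$, then $M(p,0)$ and $\sW(p)$ have the same eigenvalues.
\end{lemma}

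\begin{proof}
(i) The map $\iota$ is composed of multiplication by an invertible matrix and of one or
two maps $(a,b)\mapsto(\nabla a,b)$, where $\nabla=S_\xi-1$. Each of the latter
intertwines two operators of the form
\[
(a,b)\mapsto\big(-\om a'+\mathcal K_1(\nabla a,b),\,\mathcal K_2(\nabla a,b)\big),\qquad
(a,b)\mapsto\big(-\om a'+\nabla\mathcal K_1(a,b),\,\mathcal K_2(a,b)\big).
\]
We work in $C^\infty(T^1)$. On the kernel and on the cokernel of the intertwining map,
these operators act as $-\om\partial_\phi$. The Fourier multiplier $\la+\om\partial_\phi$
is invertible except on at most one mode. On that mode $\nabla$ is invertible, because
$(\xi,\la)$ is non-trivial. Hence $\la+\om\partial_\phi$ is bijective on $\ker\nabla$ and
on $C^\infty/\nabla C^\infty$. Neither the kernel nor the cokernel contributes to the
generalized eigenspaces, which proves (i).

(ii) For small $\xi\ne0$ the dimension is $d$ by (i) and Lemma~\ref{l:long}(i). By
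continuity it is $d$ for $\xi=0$ too.

Differentiating the family of waves in a direction $\hat p$ gives the solution
$\partial_p\sZ\,\hat p+(t\hat\om+j\hat k)\sZ'$ of the linearized chain. Write
$\partial_p\sZ\,\hat p=\hat\psi\sZ'+\hat\chi\mathsf n$. The corresponding $\zeta$ has the
time-independent profile $(S\hat\psi-\hat\psi+\hat k,\hat\chi)$, which therefore lies in
$\ker\cB(p,0)$. Suppose that it vanishes. Then $\hat k=0$ and $\hat\chi=0$. Moreover
$\dot\psi_j=0$, that is $\om\hat\psi'+\hat\om=0$, so $\hat\psi$ is constant. The variation
is thus a phase shift, and it leaves $r$, $v$ and $H$ unchanged. As $H_I\neq0$, we get
$\hat p=0$.

Consequently $\dim\ker\cB(p,0)=d$ for all $p$. The matrix of $\cB$ thus vanishes at
$\xi=0$ and can be divided by $\iu\xi$. The last assertion follows from (i) and
Lemma~\ref{l:long}(ii).
\end{proof}

\subsection{Construction of a symmetrizer}

A \emph{symbol} is a sequence $a=(a_n(p,\phi))_{n\in\Z}$ of smooth $2\times2$ matrices
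all of whose derivatives decay faster than any power of $n$, uniformly on $K\times T^1$.
It defines the Bloch operators $\sum_na_nS_\xi^n$. Their products and adjoints have the
symbols
\[
(a\#b)_n(\phi)=\sum_la_l(\phi)\,b_{n-l}(\phi+lk),\qquad (a^*)_n(\phi)=a_{-n}(\phi+nk)^*.
\]
We need the theorem of Gearhart and Pr\"uss \cite{Pru84}: a strongly continuous
semigroup on a Hilbert space grows at most like $C\e^{\gamma t}$ if the resolvent of its
generator exists and is bounded on $\re\la\ge\gamma$.

\begin{lemma}\label{l:sym}
Let \eqref{whitham} be strictly hyperbolic on $\cP$, and let all waves in $\cP$ be
spectrally stable with non-degenerate spectrum. For each compact $K\subset\cP$ there are
a symbol $q$ and a constant $c_0>0$ such that, for all $p\in K$ and $\xi\in T^1$,
\begin{equation}\label{lyap}
\om\,\partial_\phi q+q\#B+B^*\#q=0,\qquad \cQ(p,\xi):=\sum_nq_nS_\xi^n\ge c_0 .
\end{equation}
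\end{lemma}

\begin{proof}
By Lemma~\ref{l:B}(i) the spectrum of $\cB$ is imaginary. We call a Hermitian form
\emph{invariant} if it is conserved by $\e^{t\cB}$.

\emph{Step 1: local forms.} Let $\iu\nu$ be an eigenvalue of $\cB(p,\xi)$ with
$|\nu|\le|\om|/2$. We claim that the corresponding spectral subspace carries a positive
definite invariant form that depends smoothly on the parameters near $(p,\xi)$. It
suffices to find either such a form directly, or smooth rank-one projections $\pi_l$ onto
eigenvectors with $\sum_l\pi_l=1$. In the second case $\sum_l\|\pi_lw\|^2$ is invariant,
since the eigenvalues are imaginary.

At the trivial point we use the eigenprojections of $M$, whose eigenvalues are distinct.
At a non-trivial point we may replace $\cB$ by $\cA$, by Lemma~\ref{l:B}(i). Under (D1)
we take $\pm\iu\sigma$. If (D1) fails, then (D2) holds, and the Krein form equals
$\operatorname{diag}(1,-1)$ in a suitable smooth basis. Up to an imaginary multiple of the
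identity, $\cA$ then has the matrix
\[
\iu\begin{pmatrix}a&b\\-\bar b&-a\end{pmatrix},\qquad a\in\R,\ b\in\C .
\]
Spectral stability gives $|b|\le|a|$ in a neighbourhood of the base point. At the base
point, (D2) gives $a=b=0$ and $|b_\xi|<|a_\xi|$. Hence $\{a=0\}$ is a hypersurface on
which $b$ vanishes, and $b=a\beta$ with a smooth function $|\beta|<1$. After division by
$a$ the matrix has distinct eigenvalues, and we use its eigenprojections.

We compose each local form with its Riesz projection and multiply by a cut-off in
$(p,\xi)$. By compactness, a finite sum of such terms gives an operator $G(p,\xi)\ge0$
with three properties. Its integral kernel $g(p,\xi,\phi,\phi')$ is smooth, the form
$(Gw,w)$ is invariant, and $(Gw,w)>0$ for every eigenfunction with $p\in K$ and
$|\nu|\le|\om|/2$. It follows that
\begin{equation}\label{hautus}
\|w\|^2\le C\|(\cB-\iu\nu)w\|^2+C(Gw,w)\qquad\text{for }p\in K,\ \xi\in T^1,\ |\nu|\le|\om|/2 .
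\end{equation}
Indeed, a normalized sequence violating this would be bounded in $H^1$, and a subsequence
would converge to an eigenfunction with $(Gw,w)=0$.

\emph{Step 2: summation over aliases.} We define
\[
\cQ(p,\xi)=\sum_{m\in\Z}E^m\,G(p,\xi+mk)\,E^{-m}.
\]
Expand $g=\sum_ng_n(p,\phi,\phi')\e^{\iu n\xi}$. For smooth $w$, Fourier inversion in
$\phi'$ gives
\[
(\cQ w)(\phi)=\sum_n\e^{\iu n\xi}\sum_m\e^{\iu m(\phi+nk)}
\av{\e^{-\iu m\phi'}g_n(p,\phi,\phi')w(\phi')}_{\phi'}
=\sum_ng_n(p,\phi,\phi+nk)\,(S_\xi^nw)(\phi).
\]
So $\cQ$ has the symbol $q_n=g_n(p,\phi,\phi+nk)$. By \eqref{alias} each term of $\cQ$ is
invariant and non-negative. Thus $\cQ\cB+\cB^*\cQ=0$ for all $\xi$, and comparing the
coefficients of $\e^{\iu n\xi}$ gives the identity in \eqref{lyap}. Applying
\eqref{hautus} to $E^{-m}w$, with $m$ chosen such that $|\nu+m\om|\le|\om|/2$, we obtain
\begin{equation}\label{hautus2}
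\|w\|^2\le C\|(\cB-\iu\nu)w\|^2+C(\cQ w,w)\qquad\text{for all }\nu\in\R .
\end{equation}

\emph{Step 3: positivity.} Let $\delta>0$. The resolvent of $\cB$ is bounded on
$|\re\la|\ge\delta/2$. This follows from a Neumann series for large $|\re\la|$, and from
\eqref{alias} and compactness otherwise. By the theorem of Gearhart and Pr\"uss,
$f(t)=\e^{-\delta|t|}\e^{t\cB}w$ decays exponentially for smooth $w$. It satisfies
$(\partial_t-\cB)f=-\delta\operatorname{sgn}(t)f$. We apply \eqref{hautus2} to the Fourier
transform of $f$ in $t$. Plancherel's theorem and the invariance of $\cQ$ give
\[
\int_\R\|f\|^2\,\dd t\le C\delta^2\int_\R\|f\|^2\,\dd t+C\delta^{-1}(\cQ w,w).
\]
Fix $\delta$ with $C\delta^2\le\frac12$. Since $\cB+\om\partial_\phi$ is uniformly bounded,
$\|f(t)\|\ge c\|w\|$ for $|t|\le1$. Hence $\cQ\ge c_0$, uniformly in $p\in K$ and $\xi$.
\end{proof}

\subsection{The error estimate}

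For sequences $p_j\in K$ and $\vartheta_j\in\R$ we set
$(\Op(a)\zeta)_j=\sum_na_n(p_j,\vartheta_j)\zeta_{j+n}$. Norms and scalar products without
index now refer to $\ell^2$.

In the \emph{frozen} case $p_j=p$, $\vartheta_j=\phi_0+kj$, we substitute $\phi=\phi_0+kj$
and take the Fourier transform in $j$. This identifies the direct integral of $\Op(a)$ over
$\phi_0$ with the direct integral of the Bloch operators over $\xi$. As $\Op(a)$ is
continuous in $\phi_0$, bounds that hold for all Bloch operators also hold for every frozen
operator.

\begin{lemma}\label{l:op}
Suppose that $p_j$ and $\vartheta_j$ depend on $t$ and satisfy
\begin{equation}\label{slow}
|p_{j+1}-p_j|+|\dot p_j|+|\vartheta_{j+1}-\vartheta_j-k_j|+|\dot\vartheta_j-\om(p_j)|\le C\eps .
\end{equation}
Let $q$ be as in Lemma~\ref{l:sym} and $\mathsf E=\re(\Op(q)w,w)$. For small $\eps$ we have
$\frac12c_0\|w\|^2\le\mathsf E\le C\|w\|^2$, and $\dot w=\Op(B)w+f$ implies
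$\dot{\mathsf E}\le C\eps\|w\|^2+C\|f\|\|w\|$.
\end{lemma}

\begin{proof}
By \eqref{slow}, $|p_{j+n}-p_j|\le C\eps|n|$ and
$|\vartheta_{j+n}-\vartheta_j-nk_j|\le C\eps n^2$. Since symbols decay rapidly, the operators
\[
\Op(a)\Op(b)-\Op(a\#b),\qquad\Op(a)^*-\Op(a^*),\qquad
\tfrac{\dd}{\dd t}\Op(a)-\Op(\om\partial_\phi a)
\]
have norm $O(\eps)$. With \eqref{lyap} this gives the bound for $\dot{\mathsf E}$.

The upper bound for $\mathsf E$ is clear. For the lower bound, let $J$ run through all blocks
of $l$ consecutive sites. A pair $(j,j+n)$ lies in $\max(l-|n|,0)$ blocks, so
\[
\mathsf E=l^{-1}\sum_J\re(\Op(q)1_Jw,1_Jw)+O(l^{-1})\|w\|^2 .
\]
On each block, $\Op(q)$ differs from a frozen operator by $O(\eps l^2)$. Therefore
$\mathsf E\ge(c_0-Cl^{-1}-C\eps l^2)\|w\|^2$. We choose first $l$ and then $\eps$.
\end{proof}

\begin{theorem}\label{t:main}
Consider a regular family on $\cP$ such that \eqref{whitham} is strictly hyperbolic and all
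waves are spectrally stable with non-degenerate spectrum. Let a smooth modulation on
$[0,\tau_\fin]$ be given, and let $N\ge2$. There are $c,C,\eps_0>0$ such that, for
$0<\eps<\eps_0$, each solution of the chain with
$\eta:=\|z(0)-z^N(0)\|_\infty\le c\,\eps^{3/2}$ satisfies
\begin{equation}\label{main}
\sup_{0\le t\le\tau_\fin/\eps}\|z(t)-z^N(t)\|_\infty\le C\eps^{-1}(\eta+\eps^N).
\end{equation}
In particular, if $\|z(0)-z^1(0)\|_\infty=O(\eps^2)$, then
\begin{equation}\label{leading}
z_j(t)=\sZ\big(p(\eps t,\eps j),\ \eps^{-1}\Theta_0(\eps t,\eps j)+\Theta_1(\eps t,\eps j)\big)+O(\eps)
\end{equation}
uniformly for $j\in\Z$ and $0\le t\le\tau_\fin/\eps$.
\end{theorem}

\begin{proof}
\emph{Step 1: coordinates.} Let $Z$ and $\Theta$ be of order $N$, and let $Z^\perp$ denote
$Z_\phi$ rotated by a right angle. We write the solution as
\[
z_j=(Z+\chi_jZ^\perp)(\eps t,\eps j,\vartheta_j),\qquad
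\vartheta_j=\eps^{-1}\Theta(\eps t,\eps j)+\psi_j .
\]
By (R2) and the inverse function theorem, this is possible at $t=0$ with
$|\psi_j|+|\chi_j|\le C\eta$. Put $\kappa_j=\psi_{j+1}-\psi_j$ and $\zeta_j=(\kappa_j,\chi_j)$.
With all profiles evaluated at $(\eps t,\eps j,\cdot)$, the chain becomes
\begin{gather*}
(Z_\phi+\chi_jZ^\perp_\phi)(\vartheta_j)\,\dot\psi_j+Z^\perp(\vartheta_j)\,\dot\chi_j
=F(z_{j-1},z_j,z_{j+1})-(DZ+\chi_jDZ^\perp)(\vartheta_j),\\
z_{j+1}=(\cT Z+\chi_{j+1}\cT Z^\perp)(\vartheta_j+\kappa_j),\qquad
z_{j-1}=(\cT^{-1}Z+\chi_{j-1}\cT^{-1}Z^\perp)(\vartheta_j-\kappa_{j-1}).
\end{gather*}
For small $\chi_j$ we can solve for the derivatives and get
\[
(\dot\psi_j,\dot\chi_j)=\mathcal G(\eps,\eps t,\eps j,\vartheta_j;\zeta_{j-1},\zeta_j,\zeta_{j+1}),
\]
where $\mathcal G$ is smooth with bounded derivatives. At $\zeta=0$ we have
$\mathcal G=O(\eps^{N+1})$ by \eqref{resid}. At $\eps=0$, the linearization of $\mathcal G$ in
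$\zeta$ is the one that led to \eqref{frozen}, for the wave with parameters
$p_j=p(\eps t,\eps j)$. We define $(\psi,\chi)$ by this ODE in $\ell^\infty$, on the maximal
subinterval of $[0,\tau_\fin/\eps]$ on which $\|\zeta\|_\infty\le\eps$. There \eqref{slow}
holds, and Taylor's formula gives
\begin{equation}\label{zeta}
\big|\dot\zeta_j-(\Op(B)\zeta)_j\big|\le C\eps\max_{|n|\le2}|\zeta_{j+n}|+C\eps^{N+1},\qquad
|\dot\psi_j|\le C\max_{|n|\le1}|\zeta_{j+n}|+C\eps^{N+1}.
\end{equation}

\emph{Step 2: energy estimate.} Let $\rho^l_j=(1+\eps^2(j-l)^2)^{-1/2}$ and
$\|a\|_*=\sup_l\|\rho^la\|$. Then $\|a\|_\infty\le\|a\|_*\le C\eps^{-1/2}\|a\|_\infty$ and
$|\rho^l_{j+1}-\rho^l_j|\le C\eps\rho^l_j$. By \eqref{zeta}, $w=\rho^l\zeta$ solves
$\dot w=\Op(B)w+f$ with $\|f\|\le C\eps\|w\|+C\eps^{N+1/2}$. Lemma~\ref{l:op} and Gronwall's
inequality on an interval of length at most $\tau_\fin/\eps$ yield
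\[
\|\zeta(t)\|_*\le C\eps^{-1/2}\delta,\qquad\delta:=\eta+\eps^N .
\]
For small $c$ and $\eps_0$ the right-hand side is at most $\eps/2$. So the maximal interval
is all of $[0,\tau_\fin/\eps]$.

\emph{Step 3: the phase.} Integrating the second inequality in \eqref{zeta} gives
$\|\psi\|_*\le C\eps^{-3/2}\delta$. If $J$ is a block of $\lceil1/\eps\rceil$ sites that
contains $j$, then
\[
|\psi_j|\le\frac1{|J|}\sum_{i\in J}|\psi_i|+\sum_{i\in J}|\kappa_i|
\le C\eps^{1/2}\|\psi\|_*+C\eps^{-1/2}\|\zeta\|_*\le C\eps^{-1}\delta .
\]
This proves \eqref{main}. Finally, $z^2(0)-z^1(0)=O(\eps^2)$ because $\Theta_2(0,\cdot)=0$, so
\eqref{leading} follows from the case $N=2$.
\end{proof}

\begin{remark}\label{r:sharp}
Two uniform waves whose actions differ by $\eta$ drift apart in phase at the rate
$|H_{II}|\eta$, to leading order. So the factor $\eps^{-1}$ in \eqref{main} cannot be improved
if $H_{II}\ne0$. For the same reason, \eqref{leading} cannot hold for arbitrary initial errors
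of order $\eps$.
\end{remark}

\subsection{Necessity of spectral stability}

\begin{theorem}\label{t:fail}
Let $p_*$ belong to a regular family. Suppose that \eqref{whitham} is strictly hyperbolic at
$p_*$, but that the wave is not spectrally stable.

(i) For the constant modulation $p\equiv p_*$, the estimate \eqref{main} fails for every
$N\geq2$ and every $\tau_\fin>0$.

(ii) In the FPU case there is a smooth modulation on $[0,1]$, arbitrarily close to $p_*$ in
$C_b^\infty$, with the following property. There are $\eps_n\to0$, times $t_n$ with
$\eps_nt_n\to0$, and blocks $J_n$ of $\eps_n^{-1}$ sites such that, for every $N\ge0$, the
solution with $\eps=\eps_n$ and $z(0)=z^N(0)$ satisfies
\[
\liminf_{n\to\infty}\ \frac1{|J_n|}\sum_{j\in J_n}|z_j(t_n)-z^N_j(t_n)|^2>0 .
\]
\end{theorem}

\begin{proof}
Let $z^*$ be the wave, and let $\gamma>0$ be the largest real part of an eigenvalue. It is
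attained, by \eqref{alias} and compactness. Let $u_j(t)=\e^{\la t+\iu\xi j}u(\om t+kj)$ be a
corresponding solution of the linearized chain, and let $w_j(t)\not\equiv0$ be the associated
perturbation of $z_j$.

We apply the theorem of Gearhart and Pr\"uss to the direct integral of $\cA(p_*,\xi)$ over
$\xi$. As in the frozen case above, this bounds the propagator of the linearized chain from
time $s$ to time $t\geq s$ by $C\e^{4\gamma(t-s)/3}$ in $\ell^2$. By Gronwall's inequality
with an exponential weight, its matrix entries are bounded by $C\e^{C(t-s)-|j-l|}$. Using the
Cauchy--Schwarz inequality for $|j-l|\le C(t-s)$, we get the bound $C\e^{3\gamma(t-s)/2}$ in
$\ell^\infty$.

Now perturb the initial data $(x,\dot x)$ of the wave by $\re(a(u,\dot u))(0)$, where
$a\in\{\eta,\iu\eta\}$. Duhamel's formula and a continuity argument show that
\[
\|z(t)-z^*(t)-\re(aw(t))\|_\infty\le C(\eta\e^{\gamma t})^2\qquad\text{while }\eta\e^{\gamma t}\le\delta_0,
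\]
for all small $\delta_0$, with $C$ independent of $\delta_0$. The mean of
$\e^{-2\gamma t}|w_j(t)|^2$ over a period is a positive constant independent of $j$. Given a
block $J$, we can therefore choose $a$, and a time $t$ in the last period before
$\eta\e^{\gamma t}=\delta_0$, such that the root mean square of $\re(aw_j(t))$ over $J$ is at
least $c\delta_0$. Fixing $\delta_0$ small, we obtain $\delta>0$ with this property:
\begin{itemize}
\item[$(*)$] For each small $\eta$ and each block $J$, some initial perturbation of size
$O(\eta)$ produces a root mean square deviation of at least $\delta$ on $J$, at a time
$t\le C\log(1/\eta)$.
\end{itemize}
For the constant modulation we have $z^N=z^*$, so $(*)$ with $\eta=\eps^N$ proves (i).

For (ii) let $\eps_n=2^{-n}$ and $\eta_n=\exp(-\eps_n^{-1/4})$. Let $J_n$ and $J_n'$ consist of
the sites with $\eps_nj\in[4n+1,4n+2)$ and $\eps_nj\in[4n,4n+3]$, respectively. For $\eta_n$ and
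$J_n$, property $(*)$ provides a perturbation $(a_j^n,b_j^n)$ of $(x_j,\dot x_j)$ and a time
$t_n=O(\eps_n^{-1/4})$. Take $\varphi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$. At
$\tau=0$ we prescribe $\Theta_0=k_*y$, $I=I_*$ and
\[
Y_0=r_*y+\sum_{n\ge n_0}\sum_{j\in J_n'}\eps_na^n_j\,\varphi(y/\eps_n-j),\qquad
v=v_*+\sum_{n\ge n_0}\sum_{j\in J_n'}b^n_j\,\varphi(y/\eps_n-j).
\]
As $\eta_n$ decays faster than any power of $\eps_n$, these data tend to $p_*$ in $C_b^\infty$
when $n_0\to\infty$. For large $n_0$, the strictly hyperbolic system \eqref{whitham} thus has a
smooth solution on $[0,1]$ that stays close to $p_*$.

By finite speed of propagation, $p$ is constant near each point $(0,\eps_nj)$ with $j\in J_n'$,
and all correctors vanish there. Hence, for $\eps=\eps_n$, the initial positions and velocities
on $J_n'$ are exactly those of the perturbed wave in $(*)$. By the weighted Gronwall estimate,
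the data outside $J_n'$ change $z(t_n)$ on $J_n$ only by $O(\e^{Ct_n-1/\eps_n})$.

On the other hand, for $j\in J_n$ we have $p(\eps_nt_n,\eps_nj)=p_*+o(1)$,
$\Theta_1(\eps_nt_n,\eps_nj)=o(1)$ and
\[
\eps_n^{-1}\Theta_0(\eps_nt_n,\eps_nj)=k_*j+\om(p_*)t_n+O(\eps_nt_n^2).
\]
So $z^N(t_n)=z^*(t_n)+o(1)$ on $J_n$, and (ii) follows from $(*)$.
\end{proof}

Theorems \ref{t:main} and \ref{t:fail} combine as follows.

\begin{corollary}
Consider a regular family on $\cP$ for which \eqref{whitham} is strictly hyperbolic and every
spectrally stable wave has non-degenerate spectrum. Then \eqref{main} holds for all smooth
modulations if and only if all waves in $\cP$ are spectrally stable.
\end{corollary}

\section{Justification and failure for KG and FPU chains}\label{s:ex}

In both examples we continue a regular family from a limiting chain. We solve \eqref{tw} among
even profiles for the KG chain and among odd profiles for the FPU chain. The elements of $\cN$
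have the opposite parity, so (R1) allows us to use the implicit function theorem. Conditions
(R1) and (R2) are open, and $\Theta_1=0$ by Remark~\ref{r:parity}.

\subsection{From KG to Whitham's system}

Let $\Phi_1(r)=\frac\alpha2r^2$. Consider a family of periodic orbits of $\ddot x+\Phi_0'(x)=0$,
of any amplitude, with action $I$, energy $h(I)$, frequency $h'(I)$ and even profile
$\sU^0(I,\cdot)$. We set
\[
\Gamma(k,I)=\av{(\sU^0)'\,S(\sU^0)'} .
\]

\begin{theorem}
Let $\cP$ be open, with compact closure contained in $\{h''\Gamma\neq0\}$. For all small
$\alpha\ne0$ the orbits continue to a regular family on $\cP$. Where $\alpha h''\Gamma>0$, the
system \eqref{whitham} is strictly hyperbolic and all non-trivial eigenvalues are simple and
imaginary, so Theorem~\ref{t:main} applies. Where $\alpha h''\Gamma<0$, the system is elliptic
and the waves are spectrally unstable.
\end{theorem}

\begin{proof}
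Let first $\alpha=0$. Since $h''\ne0$, we have $\ker\cL=\cN$, and we can also parametrize the
orbits by $\om$. Then $\cL\,\partial_\om\sU=-2\om\sU''$ and $\dd I/\dd\om=1/h''$, which gives
(R1). Condition (R2) holds because the orbit is not an equilibrium. Both Floquet multipliers of
the orbit equal $1$. So, for every $\xi$, the only eigenvalue in the strip $|\im\la|\le|\om|/2$
is $0$, and it has multiplicity two.

For small $\alpha$ we have $H=h(I)+\frac\alpha2\av{(S\sU^0-\sU^0)^2}+O(\alpha^2)$. The
eigenvalues of $\sW$ are $H_{Ik}\pm(H_{II}H_{kk})^{1/2}$, and
$H_{II}H_{kk}=\alpha h''\Gamma+O(\alpha^2)$. This determines the type of \eqref{whitham}.

The two eigenvalues of $\cA$ in the strip are the zeros of the Schur complement
$f(\alpha,\xi,\la)$ of $\cL(\xi,\la)$ with respect to $\cN$. We normalize it by pairing with
$\sU'$, and put $s=|\e^{\iu\xi}-1|$. At $\alpha=0$,
\[
\cL(\xi,\la)(\sU'+\la\,\partial_\om\sU)=\la^2(\sU'+2\om\,\partial_\om\sU')+O(\la^3),
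\]
so $f=\la^2/h''+O(\la^3)$. The derivative $\partial_\la f(\alpha,\xi,0)$ vanishes both for
$\alpha=0$ and for $\xi=0$, so it is $O(|\alpha|s)$. Finally,
\[
\cL(\xi,0)\sU'=-\alpha\big((\e^{\iu\xi}-1)S+(\e^{-\iu\xi}-1)S^{-1}\big)\sU'
\]
gives $f(\alpha,\xi,0)=\alpha s^2(\Gamma+O(\alpha))$. For $\la=|\alpha|^{1/2}s\varsigma$ and
$\xi\ne0$ we conclude that
\[
\frac{f}{|\alpha|s^2}\longrightarrow\frac{\varsigma^2}{h''}+\operatorname{sgn}(\alpha)\,\Gamma
\qquad\text{as }\alpha\to0,
\]
uniformly in $p$, $\xi$ and bounded $\varsigma$. By Rouch\'e's theorem the two eigenvalues are
distinct, with $\varsigma^2$ close to $-\operatorname{sgn}(\alpha)h''\Gamma$. If
$\alpha h''\Gamma>0$, the symmetry $\la\mapsto-\bar\la$ forces them to be imaginary. Otherwise one
of them has positive real part.
\end{proof}

\subsection{From FPU to Whitham's system}

Let $\Phi_1(r)=\frac12r^2+\mu\Psi(r)$ with $\Psi\in C_c^\infty(\R)$. This potential is uniformly
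convex for small $\mu$. We write $\Omega(\xi)=|\e^{\iu\xi}-1|=2|\sin(\xi/2)|$.

\begin{theorem}\label{t:fpu}
Let $\cP$ be open, with compact closure contained in $\{0<k<2\pi,\ I>0\}$. For small $\mu$ the
harmonic waves continue to a regular family on $\cP$, with the following properties.

(i) Suppose $\overline\cP\subset\{\pi/2<k<3\pi/2\}$. At each point where \eqref{whitham} is
strictly hyperbolic, all non-trivial eigenvalues are simple and imaginary.

(ii) Suppose $\mu>0$ and $\Psi(r)=-r^4/4$ on a sufficiently large interval. Then \eqref{whitham} is
strictly hyperbolic on all of $\cP$, but the waves with $k=\pi/3$ and $r=0$ are spectrally
unstable.
\end{theorem}

For the chain in (ii), Theorem~\ref{t:main} thus justifies Whitham's system for wave numbers in
$(\pi/2,3\pi/2)$, whereas Theorem~\ref{t:fail}(ii) shows that it fails near $k=\pi/3$.

\begin{proof}
For $\mu=0$ we have $\om=\Omega(k)$, the profile $\sU$ is a multiple of $\sin\phi$, and
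\[
\sR=r+A\cos(\phi+k/2),\qquad A^2=2\Omega(k)I .
\]
Since $\Omega(mk)<|m|\Omega(k)$ for $|m|\ge2$, the kernel of $\cL$ is spanned by $1$, $\cos\phi$ and
$\sin\phi$. This gives (R1). Condition (R2) holds because $\sR$ and $\sU'$ differ in phase by
$k/2\notin\pi\Z$. The eigenvalues of $\cA$ are $\iu(\pm\Omega(\xi+mk)-m\om)$, $m\in\Z$.

\emph{Proof of (i).} By \eqref{alias}, a collision at $\mu=0$ amounts to
$|\Omega(\xi+mk)\pm\Omega(\xi)|=m\om$ for some $m\ge0$, with the plus sign if $m=0$. For $m=0$ this
forces $\xi=0$. For $m=1$ the triangle with vertices $1$, $\e^{\iu\xi}$, $\e^{\iu(\xi+k)}$ is
degenerate, so $\xi\in\{0,-k\}$. For $m\ge2$, the bound $\om>\sqrt2$ leaves only $m=2$ with the plus
sign. With $\xi=\beta-k$ the equation then reads
\[
\max\big(|\sin\tfrac k2\cos\tfrac\beta2|,\ |\cos\tfrac k2\sin\tfrac\beta2|\big)=\sin\tfrac k2 ,
\]
which forces $\beta=0$. All collisions are therefore trivial. Away from the trivial points, the
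eigenvalues remain simple, and hence imaginary, for small $\mu$.

Near $(0,0)$ we use the matrix $M$ of Lemma~\ref{l:B}, which is also smooth in $\mu$. By the second
and third symmetry of $\cA$, its set of eigenvalues is even in $\xi$ and invariant under
conjugation. At $\mu=0$ the eigenvalues are
\[
\pm\frac{2\sin(\xi/2)}{\xi},\qquad\frac{\Omega(k+\xi)-\Omega(k)}{\xi},\qquad
\frac{\Omega(k)-\Omega(k-\xi)}{\xi}.
\]
As $|\Omega'(k)|<1$, the first two remain simple and real for small $(\mu,\xi)$. The squared
difference $\Delta(\mu,\xi)$ of the other two is smooth, real and even in $\xi$, with
$\partial_\xi^2\Delta(0,0)=2\Omega''(k)^2>0$. So $\Delta(\mu,\xi)\ge\Delta(\mu,0)$ for small
$(\mu,\xi)$, uniformly in $p$. Under strict hyperbolicity, Lemma~\ref{l:B}(ii) gives
$\Delta(\mu,0)>0$. Hence these two eigenvalues are also simple and real.

\emph{Proof of (ii).} We have
\[
H=\tfrac12v^2+\tfrac12r^2+\Omega(k)I-\tfrac\mu4\big(r^4+6r^2\Omega(k)I+\tfrac32\Omega(k)^2I^2\big)+O(\mu^2).
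\]
The $(r,v)$-block of $\sW$ has eigenvalues near $\pm1$. The off-diagonal blocks are $O(\mu)$, so
block diagonalization changes the $(k,I)$-block only by $O(\mu^2)$. The discriminant of that block
is therefore
\[
4H_{II}H_{kk}+O(\mu^2)=\tfrac34\mu\,\Omega(k)^3I+O(\mu^2)>0,
\]
where we used $\Omega''=-\Omega/4$. This proves strict hyperbolicity.

Now let $k=\pi/3$ and $r=0$, so that $\om=1$ at $\mu=0$. There $\cL(\xi,\iu\nu)$ multiplies
$\e^{\iu m\phi}$ by $d_m=\Omega(\xi+mk)^2-(\nu+m)^2$. Choose $\xi_0\in(0,\pi)$ with
$\sin(\xi_0/2)=1/\sqrt3$, and $\nu_0=\sqrt{2/3}$. Then $\Omega(\xi_0\pm k)=1\pm\nu_0$, so
$d_{\pm1}=0$ at $(\xi_0,\nu_0)$. No other $d_m$ vanishes there: $d_0=\frac23$,
$d_{-2}=2\nu_0-\frac73$, and $|\nu_0+m|>2$ for the remaining $m$.

The Schur complement of $\cL(\xi,\iu\nu)$ with respect to $\e^{\pm\iu\phi}$ is thus a $2\times2$
matrix, analytic in $\nu$ and Hermitian for real $\nu$. Its diagonal entries are $d_{\pm1}+O(\mu)$.
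Its off-diagonal entries are $\mu b+O(\mu^2)$ and $\mu\bar b+O(\mu^2)$ for real $\nu$, where at
$\xi_0$
\[
|b|=\Omega(\xi_0+k)\,\Omega(\xi_0-k)\,\big|\av{\Psi''(\sR)\e^{2\iu\phi}}\big|=\tfrac14A^2\ne0 .
\]
The curves $d_1=0$ and $d_{-1}=0$ cross transversally at $(\xi_0,\nu_0)$, since their slopes are
$\cos\frac{\xi_0+k}2>0$ and $-\cos\frac{\xi_0-k}2<0$. So both diagonal entries vanish at a real
point $(\xi_\mu,\nu_\mu)$ that tends to $(\xi_0,\nu_0)$. For $\xi=\xi_\mu$ and
$\nu=\nu_\mu+\mu\varsigma$, the determinant divided by $\mu^2$ converges locally uniformly to
\[
\partial_\nu d_1\,\partial_\nu d_{-1}\,\varsigma^2-|b|^2=-\tfrac43\varsigma^2-|b|^2 .
\]
The zeros of the limit are not real. By Rouch\'e's theorem, the wave is spectrally unstable for
small $\mu>0$.
\end{proof}

\subsection{Outlook}

Two questions are not settled here. First, our theorems say nothing about spectrally stable waves
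with degenerate collisions, such as Jordan blocks or tangential crossings of opposite Krein sign.
Second, Theorem~\ref{t:main} requires the initial data to contain the first corrector, as in
$z^1(0)$. Remark~\ref{r:sharp} shows that general errors of order $\eps$ are not admissible, but we
do not know whether \eqref{leading} holds in the stable case for the particular uncorrected data
$\sZ(p,\eps^{-1}\Theta_0)$.

\end{document}
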